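\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\e}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}

\begin{document}

\title{Beyond the classical fluctuation bounds for elastic manifolds in random media}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study a $d$-dimensional elastic manifold of linear size $L$ in a random potential of finite range, for $d=2,3$ and any codimension. Classical arguments bound the variance of its free energy by $L^d$ and its height by $L^{(4-d)/4}$. We improve both bounds by a power of $L$, at every temperature including zero. In particular, the roughness exponent is strictly smaller than $(4-d)/4$, as predicted by the replica calculation of M\'ezard and Parisi and by the functional renormalization group.
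\end{abstract}

\section{Introduction}

A central task in the theory of disordered systems is to understand how much of Parisi's picture can be reached by classical methods. For the leading order of the free energy, Auffinger and Chen \cite{AC} gave an answer through a Legendre duality between a Hamiltonian and its square, and they applied it to mean field spin glasses. In finite dimensions, the main predictions concern the next order, where the free energy fluctuates and the geometry of typical configurations is decided. The standard test case is the elastic manifold, a model for domain walls in disordered magnets and for other pinned interfaces.

Let $Q_L=\{1,\dots,L\}^d$. A configuration is a map $\phi:Q_L\to\R^n$ that vanishes on the boundary. Given independent random potentials $V_v:\R^n\to\R$, the Hamiltonian and the free energy are
$$
H(\phi)=\sum_{v}V_v(\phi_v)-\frac12\sum_{u\sim v}\|\phi_u-\phi_v\|_2^2,
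\qquad
F_L=\frac1\beta\log\int e^{\beta H(\phi)}d\phi .
$$
Two classical arguments apply. A martingale decomposition over the sites shows that $F_L$ fluctuates on a scale of at most $L^{d/2}$. Next, a linear perturbation of $H$ can be absorbed by shearing the potential, and a Legendre transform then shows that a displacement of height $h$ requires an energy fluctuation of order $h^2L^{d-2}$. Together these give $h\lesssim L^{(4-d)/4}$ for $d\le3$. At zero temperature this was proved by Dembin, Elboim, Hadas and Peled \cite{DEHP}. They also obtained lower bounds with exponent $(4-d)/(4+n)$, and showed that the manifold is localized for $d\ge5$.

The physical theories predict that the upper bounds are never sharp for a potential of finite range. M\'ezard and Parisi \cite{MP} applied replica symmetry breaking to this model and found a smaller roughness exponent. Their formula for the free energy in the limit $n\to\infty$ was established by Ben Arous and Kivimae \cite{BK}. For $n=1$, the renormalization group gives the exponent $0.208(4-d)$ to first order in $4-d$ \cite{F}, and simulations give about $0.41$ for $d=2$ and $0.22$ for $d=3$ \cite{M}.

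Rigorous improvements of the martingale bound have mostly been logarithmic. They begin with Benjamini, Kalai and Schramm \cite{BKS} for first passage percolation, and were extended to lattice minimal surfaces by Dembin and Garban \cite{DG}. A power improvement was recently obtained by Basu, Sidoravicius and Sly \cite{BSS} for the geodesics of planar Riemannian first passage percolation; see also Armstrong and Bou-Rabee \cite{AB}. These are one-dimensional objects, for which a boundary condition is a pair of points. To our knowledge, no power improvement was known for surfaces.

In this paper we prove one, for $d=2,3$, every codimension and every temperature. The gain is small, and we do not determine the true exponents. We also make no new claim about the duality of \cite{AC} itself. We use its passage from a linear perturbation to its square, locally and at all scales, to convert concentration of the free energy into regularity of the manifold. That regularity then improves the concentration at the next scale.

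Several other ingredients have precedents. The shear identity is the main tool of \cite{DEHP}. Averaging over translations goes back to \cite{BKS}. An induction on scales with a constant gain at each step is used in \cite{BSS,AB}, and we count the boxes met by a spectral sample in the spirit of \cite{GPS}. The new difficulty is that the boundary of a box carries a number of degrees of freedom that grows with the box, so one cannot take a union bound over boundary conditions. We instead prove concentration separately for every boundary \emph{law}, with a controlled dependence on its range, and show that this property reproduces itself.

\section{Power savings}

\subsection{Main results}

Let $d\in\{2,3\}$ and $n\ge1$, and let $|x|$ denote the maximum norm on $\R^n$. Suppose that $(V_v)_{v\in\Z^d}$ are i.i.d.\ random continuous functions on $\R^n$. We assume the following.
\begin{itemize}
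\item[(A0)] For every $a\in\R^n$, the functions $V_0(\cdot+a)$ and $V_0$ have the same law.
\item[(A1)] There is $\varrho<\infty$ such that the restrictions of $V_0$ to two sets at distance greater than $\varrho$ are independent.
\item[(A2)] There is $\lambda_0>0$ such that $\e\exp(\lambda_0\sup_{|x|\le1}|V_0(x)|)<\infty$.
\end{itemize}

\begin{remark}[Generality]\rm
The potential need not be Gaussian, smooth or positively associated. A rescaling of $\phi$ and $V$ reduces any $\beta<1$ to $\beta=1$, so we take $\beta\ge1$.
\end{remark}

A cube $Q$ of side $r$ is a translate of $Q_r$. Its interior $Q^\circ$ consists of the vertices whose neighbors all lie in $Q$, and $\partial Q=Q\setminus Q^\circ$. Set
$$
\cE(\phi)=\frac12\sum_{\{u,v\}\subset Q,\ u\sim v}\|\phi_u-\phi_v\|_2^2,\qquad
H_Q(\phi)=\sum_{v\in Q}V_v(\phi_v)-\cE(\phi).
$$
A \emph{boundary law} of range $M$ is a nonzero finite measure $b$ on $(\R^n)^{\partial Q}$ supported on $\{\max_{\partial Q}|\phi|\le M\}$. Its free energy is
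$$
F_Q^b=\frac1\beta\log\int e^{\beta H_Q(\phi)}\,b(d\phi_{\partial Q})\,d\phi_{Q^\circ},
$$
and $\la\cdot\ra$ denotes the corresponding Gibbs average. We write $F_L$ for the case $Q=Q_L$, $b=\delta_0$. For $\beta=\infty$, $F_L$ is the maximum of $H_{Q_L}$ over configurations vanishing on the boundary, and $\la\cdot\ra$ is evaluation at the a.s.\ unique maximizer.

\begin{theorem}[Power savings]\label{main}
There is $c=c(d,n)>0$ with the following property. If (A0), (A1) and (A2) hold, there is $A'<\infty$ such that for all $L\ge8$ and $\beta\in[1,\infty]$,
\begin{itemize}
\item[$(i)$] $\Var F_L\le A'L^{d-2c}$,
\item[$(ii)$] $\displaystyle\e\Bigl\la\exp\frac{\max_{v}|\phi_v|^2}{A'L^{(4-d)/2-c}}\Bigr\ra\le2$.
\end{itemize}
\end{theorem}

Thus the energy exponent is at most $d/2-c$ and the roughness exponent is at most $(4-d)/4-c/2$. The constant $c$ depends neither on the potential nor on the temperature.

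Theorem \ref{main} follows from a bound that is uniform in the boundary law. For $0<c\le1/100$ and $A\ge1$, define the energy and height scales
$$
s(r)=Ar^{d/2-c},\qquad w(r)=A^{1/2}r^{\zeta},\qquad\zeta=\frac{4-d}4-\frac c2\in\Bigl[\frac15,\frac12\Bigr].
$$
They satisfy $w(r)^2=s(r)r^{2-d}$. We call $r$ \emph{dyadic} if it is a power of $2$.

\begin{theorem}[Uniform concentration]\label{unif}
There is $c=c(d,n)>0$ and, under (A0), (A1) and (A2), a constant $A$ such that the following property $P(r)$ holds for every dyadic $r$. For every $\beta\in[1,\infty)$, every cube $Q$ of side $r$, every $K\ge1$ and every boundary law $b$ of range $Kw(r)$,
$$
\e\exp\frac{|F_Q^b-\e F_Q^b|}{s(r)}\le e^{\sqrt K}.
$$
\end{theorem}

\subsection{Examples}

\subsubsection{Gaussian potentials}
A centered stationary Gaussian field with a smooth, compactly supported covariance satisfies (A0)--(A2). This includes the smoothed white noise studied in \cite{DEHP}. For $n=1$, the roughness exponent of that model was known to lie in $[2/5,1/2]$ for $d=2$ and in $[1/5,1/4]$ for $d=3$. Theorem \ref{main} excludes a neighborhood of each upper endpoint.

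\subsubsection{Point impurities}
Let $V_0(x)=\sum_{y\in\Pi}f(x-y)$, where $\Pi$ is a homogeneous Poisson process and $f$ is continuous with compact support. Then (A0)--(A2) hold, whatever the sign of $f$.

Some decorrelation assumption such as (A1) is necessary. If $V_v$ is a nondegenerate random constant, then $\Var F_L$ is proportional to $L^d$.

\subsection{Chaos in disorder}

Chatterjee's link between small variance and chaos \cite{C} gives a polynomial rate of chaos. Let $V$ be Gaussian as above, with covariance $\Gamma$. Put $V^t=e^{-t}V+\sqrt{1-e^{-2t}}\,V'$, where $V'$ is an independent copy of $V$.

\begin{corollary}
Let $1\le\beta<\infty$ and $L\ge8$. Sample $\phi$ and $\phi'$ independently from the Gibbs measures of $V$ and $V^t$. Then
$$
\e\Bigl\la\frac1{L^d}\sum_{v\in Q_L}\Gamma(\phi_v-\phi'_v)\Bigr\ra\le\frac{A'L^{-2c}}{1-e^{-t}}.
$$
\end{corollary}

\begin{proof}
The Gibbs average of $\sum_v\Gamma(\phi_v-\phi_v')$ is the inner product of the Malliavin derivatives of $F_L$ at $V$ and at $V^t$. Its mean is $\sum_{k\ge1}ke^{-(k-1)t}\sigma_k^2$, where $\sigma_k^2$ is the variance of the $k$th Wiener chaos of $F_L$. Since $ke^{-(k-1)t}\le(1-e^{-t})^{-1}$, the claim follows from Theorem \ref{main}$(i)$.
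\end{proof}

\subsection{Proofs of Theorems \ref{main} and \ref{unif}}

We prove $P(R)$ by induction on dyadic $R$. Lemmas \ref{local} and \ref{reg} turn the induction hypothesis into regularity of $\phi$. Lemma \ref{tail} reduces $P(R)$ to a bound on the variance. That bound comes from Lemma \ref{isol}, which shows that a small box has little effect on the free energy once its surroundings are averaged out.

Fix $\beta\in[1,\infty)$. Constants $C$ depend only on $d$ and $n$; in particular they do not depend on $c$, $A$, $\beta$ or the law of $V$. The norms $\|\cdot\|_p$ are taken under $\e\la\cdot\ra$. A nonnegative function $\eta$ of $(V,\phi)$ is called \emph{tame} if $\e\la e^{\eta/C}\ra\le C$. Averages of tame variables, and sums of boundedly many, are tame. For a set $J$ of vertices, $\e_J$ integrates out $(V_v)_{v\in J}$, and $D_J=1-\e_J$. Also $\osc_J\phi=\max_{u,v\in J}|\phi_u-\phi_v|$.

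By (A0) and (A2), each $V_v$ grows at most logarithmically a.s., so our partition functions are finite. Write $F=F_Q^b$. For a set $\cA$ of configurations, let $F_\cA$ and $\la\cdot\ra_\cA$ be defined by restricting the integral to $\cA$. Sets of zero reference measure are always discarded. We use three elementary facts.

\emph{Restriction.} If $\e\la1_{\cA^c}\ra\le\varepsilon$, then by Markov's inequality
\begin{equation}\label{restr}
\p(0\le F-F_\cA\le1)\ge1-2\varepsilon.
\end{equation}

\emph{Markov property.} Let $J\subset Q$ be a cube. Suppose that the definition of $\cA$ does not involve $\phi_{J^\circ}$, and that $\phi_{\partial J}$ is bounded on $\cA$. Integrating out $\phi_{Q\setminus J}$ shows that $F_\cA=F_J^{b'}$, for a boundary law $b'$ that depends only on the potentials outside $J$. By (A0), we may measure the range of $b'$ from any fixed point of $\R^n$.

\emph{Shear.} Let $g:Q\to\R^n$ vanish outside $J^\circ$. Put $V^g_v(x)=V_v(x+g_v)$ and $\ell_g(\phi)=\sum_{u\sim v}(g_u-g_v)\cdot(\phi_u-\phi_v)$, the sum being over edges. Then $V^g$ has the law of $V$. If $\cA$ does not involve $\phi_{J^\circ}$, the change of variables $\phi\mapsto\phi-g$ gives
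\begin{equation}\label{shear}
F_\cA(V^g)-F_\cA(V)=\frac1\beta\log\la e^{\beta\ell_g}\ra_\cA-\cE(g).
\end{equation}

For a cube $J\subset Q$ of side $r$, define
$$
\lambda_J(\phi)=\Bigl(1+\frac{\osc_{\partial J}\phi}{w(r)}\Bigr)^{1/2}+\log\Bigl(2+\frac{\max_{\partial J}|\phi|}{w(r)}\Bigr).
$$

\begin{lemma}\label{local}
Let $J\subset Q$ be a cube of side $r$, and assume $P(r)$.
\begin{itemize}
\item[$(i)$] For $p\ge1$, $\|D_JF\|_p\le Cs(r)(p+\|\lambda_J\|_p)$.
\item[$(ii)$] If $\cA$ does not involve $\phi_{J^\circ}$ and $\lambda_J\le\lambda$ on $\cA$, then $\e_Je^{|D_JF_\cA|/s(r)}\le e^{C\lambda}$.
\item[$(iii)$] If $g$ vanishes outside $J^\circ$, there is a tame $\eta$ such that
$$\ell_g(\phi)^2\le Cs(r)\cE(g)\bigl(\eta+\lambda_J(\phi)\bigr).$$
\end{itemize}
\end{lemma}

\begin{proof}
Write $s=s(r)$ and $w=w(r)$, and fix $v_J\in\partial J$. Partition the configurations into classes $T=(z,i)\in\Z^n\times\mathbb N$ by the conditions
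$$\phi_{v_J}\in w(z+[0,1)^n),\qquad i=1+\lfloor\osc_{\partial J}\phi/w\rfloor.$$
On $T$ we have $|\phi-wz|\le2iw$ on $\partial J$. The Markov property and $P(r)$ give $\e_Je^{|D_JF_T|/s}\le e^{\sqrt{2i}}$. Hence
$$
\xi=\log\Bigl(1+\sum_{T=(z,i)}e^{-2\sqrt i}(1+|z|)^{-n-1}e^{|D_JF_T|/s}\Bigr)
$$
satisfies $\e_Je^\xi\le C$. Moreover $|D_JF_T|\le s(\xi+C\lambda_J(\phi))$ for $\phi\in T$.

Let $V'$ be obtained from $V$ by resampling the potentials in $J$, or by a shear supported in $J^\circ$. Primes refer to $V'$. In either case $\e_JF_T$ is unchanged, so
\begin{equation}\label{class}
|F_T-F_T'|\le s\bigl(\xi+\xi'+C\lambda_J(\phi)\bigr),\qquad\phi\in T.
\end{equation}

Take $V'$ resampled. Jensen's inequality gives
$$F-F'\le\sum_T\la1_T\ra(F_T-F'_T)\le s(\xi+\xi'+C\la\lambda_J\ra).$$
Since $F-F'$ is symmetric and $\|D_JF\|_p\le\|F-F'\|_p$, this proves $(i)$. Repeating the construction with the classes $T\cap\cA$ gives $|F_\cA-F'_\cA|\le s(\xi+\xi'+C\lambda)$. As $\xi$ and $\xi'$ are independent given the potentials outside $J$, $(ii)$ follows.

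For $(iii)$ we recover the square from a grid of linear functions, as in \cite{AC}. Assume $g\ne0$. Let $t=\pm k(s/\cE(g))^{1/2}$ with $k\ge1$ an integer, and for $\phi\in T$ set
$$
\eta_t(\phi)=\beta\bigl(t\ell_g(\phi)-t^2\cE(g)-F_T(V^{tg})+F_T(V)\bigr).
$$
By \eqref{shear}, $\la e^{\eta_t}\ra=1$. Therefore
$$\eta=\xi+\sup_{t}\bigl(\xi(V^{tg})+\eta_t^+-k\bigr)^+$$
is tame. Put $x=|\ell_g(\phi)|/(s\cE(g))^{1/2}$. Since $\beta,s\ge1$, \eqref{class} yields $kx-k^2\le\eta+k+C\lambda_J$ for every $k\ge1$. The choice $k=\lceil(\eta+C\lambda_J)^{1/2}\rceil$ gives $x\le2k+1$.
\end{proof}

In the next lemma $Q$ has side in $(R/2,R]$. For a cube $J\subset Q$ of side $r$, set
$$
d_J=r+\dist(J,\partial Q),\qquad\omega_J=(R/d_J)^{1/4}\ge1.
$$
If $r=2^{-k}R$, then $\zeta\le1/2$ gives
\begin{equation}\label{weights}
\frac{w(R)}{w(r)}\frac r{d_J}\le2^{-k/2}\omega_J^4\le\omega_J^2.
\end{equation}
When $Q$ has side $R$, let $\cP_k$ be its partition into cubes of side $2^{-k}R$. Summing over the layers parallel to $\partial Q$, we get
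\begin{equation}\label{avg}
\frac1{|\cP_k|}\sum_{J\in\cP_k}\omega_J^4\le Ck,\qquad k\ge1.
\end{equation}

\begin{lemma}\label{reg}
Let $R\ge8$ be dyadic and assume $P(r)$ for all dyadic $r<R$. Let $Q$ have side in $(R/2,R]$ and let $b$ have range $Kw(R)$, $K\ge1$. There is a tame $\Xi\ge1$ such that, with $m=K+\sqrt\Xi$,
\begin{equation}\label{sup}
\max_Q|\phi|\le Cm\,w(R),
\end{equation}
and for every cube $J\subset Q$ of side $r=2^{-k}R$, $k\ge1$,
\begin{equation}\label{osc}
\osc_J\phi\le C\Bigl(w(r)(\Xi+k+\log K)^{1/2}+m\,w(R)\frac r{d_J}\Bigr).
\end{equation}
Consequently, for $p\ge1$,
\begin{equation}\label{infl}
\|\lambda_J\|_p\le Cp(k+K)\omega_J,\qquad\|D_JF\|_p\le Cp(k+K)\omega_Js(r).
\end{equation}
\end{lemma}

\begin{proof}
For a cube $U$, let $h_U$ be the harmonic extension of $\phi_{\partial U}$, and let $G_U$ be the Dirichlet Green function of the graph Laplacian on $U^\circ$. We use two standard estimates \cite[Chapters 4 and 6]{LL}. First, if $U$ has side $r$ and $u$ is harmonic in $U^\circ$, then on the central half of $U$,
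$$|u|+r|\nabla u|\le C\times\text{the root mean square of $u$ over the central three quarters.}$$
Second, $G_U(y,z)\le Cr^{2-d}$ when $|y-z|\ge r/64$.

\emph{Step 1: one scale.} For dyadic $4\le r<R$, let $\cU_r$ be the family of cubes in $Q$ of side $r$. When $r\ge64$, keep only those with corner in $(r/16)\Z^d$.

Take $r\ge64$, $U\in\cU_r$ and $U'\in\cU_{r/2}$ with $U'\subset U$. The function $u=h_{U'}-h_U$ is harmonic inside $U'$. For $y$ in the central three quarters of $U'$, the $i$th coordinate of $u(y)$ equals $\ell_g(\phi)$, where $g=(G_U(y,\cdot)-G_{U'}(y,\cdot))e_i$. Here
$$2\cE(g)=G_U(y,y)-G_{U'}(y,y)\le\max_{z\in\partial U'}G_U(z,y)\le Cr^{2-d}.$$
Apply Lemma \ref{local}$(iii)$ in $U$ and average over $y$. We obtain a tame $\eta_U$ such that, for all such $U'$,
$$|u|+r|\nabla u|\le Cw(r)(\eta_U+\lambda_U)^{1/2}\quad\text{on the central half of }U'.$$
For $r\le32$, the choice $g=G_U(y,\cdot)e_i$ gives the same bound for $|\phi-h_U|$ on $U$.

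If $r=2^{-k}R$, then $|\cU_r|\le C2^{kd}$. So there is a tame $\Xi\ge1$ with $\eta_U\le\Xi+Ck$ for all $k$ and all $U\in\cU_r$. With $\mu=\max_Q|\phi|/w(R)$, the bounds above are at most $C\delta(U)$, where
$$
\delta(U)=w(r)\bigl(\Xi+k+\log(2+\mu)\bigr)^{1/2}+w(r)^{3/4}(\osc_U\phi)^{1/4}.
$$

A \emph{chain} for $x$ is a decreasing sequence $U_0\supset U_1\supset\dots\supset U_l$ of cubes from these families. The side is halved at each step, the last side is $32$, and $x$ lies in the central half of each cube. Choosing at each scale a cube with center nearest to $x$ produces a chain. Along a chain,
\begin{equation}\label{chain}
\phi(x)=h_{U_0}(x)+\sum_{i<l}(h_{U_{i+1}}-h_{U_i})(x)+(\phi-h_{U_l})(x).
\end{equation}

\emph{Step 2: the maximum.} Put $a=1/10$ and $\Theta=w(R)(\sqrt\Xi+\mu^{1/4})$. Since $\osc_U\phi\le2\mu w(R)$ and $\zeta\ge1/5$, we have $\delta(U)\le C\Theta(r/R)^a$.

Let $x\in Q^\circ$ and $\rho=\rho(x)=\dist(x,\partial Q)$. If $\rho\ge64$, let $U$ be the first cube of a chain for $x$, with side in $(\rho/2,\rho]$. Otherwise let $U\in\cU_4$ contain $x$ in its interior. Let $X$ be the point at which simple random walk from $x$ hits $\partial U$, and write $\mathbf E$ for expectation over this walk. By Step 1 and \eqref{chain},
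$$|\phi(x)|\le\mathbf E|\phi(X)|+C\Theta(\rho/R)^a.$$
Let $Y$ be the change in the distance to the face of $Q$ nearest to $x$. Then $\rho(X)\le\rho+Y$, $\mathbf EY=0$, $|Y|\le C\rho$ and $\mathbf EY^2\ge\rho^2/C$. Strict concavity gives $\mathbf E\rho(X)^a\le(1-1/C)\rho^a$.

Hence, for a large constant $C'$, the function $f=|\phi|-C'\Theta(\rho/R)^a$ satisfies $f(x)<\mathbf Ef(X)$ at every interior point. Its maximum is therefore attained on $\partial Q$. This gives $\mu\le K+C'(\sqrt\Xi+\mu^{1/4})$, which implies \eqref{sup}.

\emph{Step 3: oscillations.} Let $B_J$ be the expression in parentheses in \eqref{osc}, and put $\kappa=\max(1,\max_J\osc_J\phi/B_J)$. By \eqref{sup}, a cube $U$ of side $r'=2^{-k'}R$ satisfies
\begin{equation}\label{delta}
\delta(U)\le C\kappa^{1/4}\Bigl(w(r')(\Xi+k'+\log K)^{1/2}+w(r')^{3/4}\bigl(m\,w(R)r'/d_U\bigr)^{1/4}\Bigr).
\end{equation}

If $d_J\le Cr$, then \eqref{sup} already gives $\osc_J\phi\le CB_J$. Otherwise take $x,y\in J$. Choose chains for them that start from a common cube of side comparable to $d_J$ and coincide, with $J$ in the central half, until the side is of order $r$. We may arrange that all their cubes satisfy $d_U\ge d_J/C$.

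Subtract the two expansions \eqref{chain}. The term $h_{U_0}$ contributes at most $Cm\,w(R)r/d_J$, by the gradient estimate and \eqref{sup}. A cube $U$ of side $r'$ contributes at most $C\min(1,r/r')\delta(U)$. Apart from the slowly varying factor involving $k'$, the two terms of \eqref{delta} are powers of $r'$ with exponents $\zeta$ and $(3\zeta+1)/4$. Both exponents lie in $[1/5,5/8]$, so the sum over $r'$ is dominated by $r'=r$. Thus $\osc_J\phi\le C\kappa^{1/4}B_J$ for all $J$, and $\kappa\le C$. This proves \eqref{osc}.

Finally, \eqref{weights}, \eqref{sup} and \eqref{osc} give $\lambda_J\le C(k+K+\Xi)\omega_J$. Now \eqref{infl} follows from Lemma \ref{local}$(i)$.
\end{proof}

The next lemma shows that the tails improve automatically from one scale to the next.

\begin{lemma}\label{tail}
There are $K_0$ and $\varepsilon_0>0$, depending only on $d$ and $n$, with the following property. Let $R\ge8$ be dyadic and assume $P(r)$ for all dyadic $r<R$. Let $Q$ have side $R$ and let $b$ have range $Kw(R)$, $K\ge1$. If $K\ge K_0$, or if $\Var F\le\varepsilon_0s(R)^2$, then $\e e^{|F-\e F|/s(R)}\le e^{\sqrt K}$.
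\end{lemma}

\begin{proof}
Fix $y\ge1$. Put $m_0=2(K+\sqrt y)$ and $k=\min(\log_2R,\lceil4\log_2m_0\rceil)$, so that $k\ge3$. Let $r=2^{-k}R$. With $\e\la\cdot\ra$-probability at least $1-e^{-y}$ we have $\Xi\le Cy$. On this event, Lemma \ref{reg} and \eqref{weights} give $\lambda_J\le\bar\lambda_J$ for all $J\in\cP_k$, where
$$
\bar\lambda_J^2=C\bigl(\log^2m_0+\sqrt y+m_0^{-1}\omega_J^4\bigr).
$$
Here we used that either $2^{-k/2}\le m_0^{-2}$, or $r=1$ and the oscillation vanishes. By \eqref{avg} and $c\le1/100$,
$$
\sum_{J\in\cP_k}s(r)^2\bar\lambda_J^2\le Cs(R)^22^{2ck}(\log^2m_0+\sqrt y)\le Cs(R)^2K^{0.1}y^{0.55}.
$$

Let $\cA=\{\lambda_J\le\bar\lambda_J\text{ for all }J\in\cP_k\}$. This set involves no interior vertex of any $J\in\cP_k$. Reveal the potentials cube by cube. By Lemma \ref{local}$(ii)$ and Jensen's inequality, the Doob increment $Z_J$ of $F_\cA$ satisfies $\e(e^{|Z_J|/s(r)}\mid\text{past})\le e^{C\bar\lambda_J}$.

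If $Z$ is centered and $\e e^{|Z|}\le e^\lambda$ with $\lambda\ge1$, then $\log\e e^{tZ}\le Ct^2\lambda^2$ for $|t|\le1$. Indeed, $\e e^{|Z|/\lambda}\le e$ handles $|t|\lambda\le1$, and Jensen's inequality handles $|t|\lambda\ge1$. Apply this with $t=\pm3s(r)/s(R)$, which is allowed because $k\ge3$. Let $F'$ be an independent copy of $F$, and put $W=|F-F'|/s(R)$. Together with \eqref{restr} we obtain
$$
\p(W>x+1)\le4e^{-y}+2\exp(-3x+CK^{0.1}y^{0.55}).
$$
Taking $y=2x$ gives $\p(W>x)\le Ce^{-2x}$ for $x\ge CK^{1/4}$.

Hence $\e e^W\le e^{CK^{1/4}}+C$, which is at most $e^{\sqrt K}$ when $K\ge K_0$. For $K\le K_0$ we have $\e e^{3W/2}\le C$. By uniform integrability, $\e e^W\le e$ once $\e W^2\le2\varepsilon_0$ with $\varepsilon_0$ small. In both cases Jensen's inequality finishes the proof.
\end{proof}

We now turn to the variance. Let $j$ be a large integer, and set
$$q=2^{-j},\qquad h=50j,\qquad\bar k=jh+1.$$
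From here on, $a\lesssim a'$ means $a\le Cj^Ca'$. For $k\ge1$ define
$$
\cI_k=\sum_{I\in\cP_k}\|D_IF\|_2^2,\qquad
\cN_k=\sum_{I\in\cP_k}\ \sum_{J\in\cP_{k+h},\,J\subset I}\|\e_{I\setminus J}D_JF\|_2^2.
$$
Let $F=\sum_{S\subset Q}F_S$ be the Efron--Stein decomposition with respect to the potentials. Then $D_IF$ collects the terms for which $S$ meets $I$, while $\e_{I\setminus J}D_JF$ collects those with $\emptyset\ne S\cap I\subset J$. A set that meets $I$ meets at least two of its subcubes $J$, unless it is of this second kind. Therefore
\begin{equation}\label{rec}
\Var F\le\cI_1,\qquad2\cI_k\le\cI_{k+h}+\cN_k.
\end{equation}

\begin{lemma}\label{isol}
Assume $c\le1/\bar k$, $A\ge2^j$ and $\sqrt A>\varrho$. Let $R\ge2^{\bar k}$ be dyadic and assume $P(r)$ for all dyadic $r<R$. Let $Q$ have side $R$ and let $b$ have range $K_0w(R)$. Then
$$\cN_k\lesssim q^2s(R)^2,\qquad1\le k\le\bar k-h.$$
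\end{lemma}

\begin{proof}
For a cube $U$, write $r_U$ for its side, $s_U=s(r_U)$ and $w_U=w(r_U)$. Since $c\bar k\le1$, the sum of $s_U^2$ over a partition of level at most $\bar k$ is at most $4s(R)^2$. The same holds inside any subcube, with its own side in place of $R$.

We use three scales: cubes $I\in\cP_k$, \emph{windows} $B\in\cP_{k+44j}$, and small cubes $J\in\cP_{k+h}$. They satisfy
\begin{equation}\label{ratios}
w_B\le2q^{11}w_I,\qquad s_J\le2q^6s_B.
\end{equation}
For $B\subset I$, let $\Pi_B=\sum_{J\subset B}\e_{I\setminus J}D_J$. For fixed $I$ these are mutually orthogonal projections. Moreover $\Pi_B=\Pi_BD_B$ and $\cN_k=\sum_B\|\Pi_BF\|_2^2$.

Discard a window $B\subset I$ if $d_B\le q^4R$ or $\dist(B,I^c)\le q^4r_I$. The discarded windows form a fraction at most $Cq^4$ of all windows. By \eqref{infl}, \eqref{avg} and the Cauchy--Schwarz inequality, their contribution to $\cN_k$ is $\lesssim q^2s(R)^2$. Every remaining window has $\omega_B\le q^{-1}$.

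Let $y=C_1j^2$, where the constant $C_1$ is chosen below. Put
$$K_1=Cyq^{-2},\qquad\rho_1=CK_1w_B,\qquad N=q^{-6},\qquad a_i=3i\rho_1e_1\quad(1\le i\le N),$$
with sufficiently large constants $C$. For a set $U$ of vertices, let $\tau_U^a$ act on random variables by replacing $V_v$ with $V_v(\cdot+a)$ for $v\in U$. Set $\bar\tau_U=N^{-1}\sum_i\tau_U^{a_i}$. These operators are contractions, and they commute with all the $\e_{U'}$.

\emph{Step 1: translation changes little.} Fix $I$. Let $\chi$ vanish outside $I^\circ$ and equal $1$ at distance at least $q^4r_I$ from $I^c$. We can choose it so that $g=a_i\chi$ satisfies $\cE(g)\le C|a_i|^2r_I^{d-2}q^{-4}$. By \eqref{ratios}, $|a_i|\lesssim q^{-8}w_B\lesssim q^3w_I$, and so $\cE(g)\lesssim q^2s_I$.

By \eqref{shear} and Jensen's inequality, $F(V^g)-F(V)\ge\la\ell_g\ra-\cE(g)$. The same inequality with $(V^g,-g)$ in place of $(V,g)$ bounds the difference from above. Lemma \ref{local}$(iii)$ and \eqref{infl} now give
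$$\|F(V^g)-F(V)\|_2\lesssim q\,\omega_Is_I.$$

Let $B\subset I$ be a remaining window. Then $\Pi_BF$ does not depend on the potentials in $I\setminus B$, and $g=a_i$ on $B$. Hence $\Pi_B[F(V^g)]=\tau_B^{a_i}\Pi_BF$. Averaging over $i$ and using orthogonality,
\begin{equation}\label{smear}
\sum_{B\subset I}\|\Pi_BF\|_2^2\lesssim\sum_{B\subset I}\|\bar\tau_B\Pi_BF\|_2^2+q^2\omega_I^2s_I^2,
\end{equation}
where both sums are over the remaining windows. In view of \eqref{avg}, it is enough to prove that each remaining window satisfies
\begin{equation}\label{goal}
\|\bar\tau_B\Pi_BF\|_2\lesssim qs_B.
\end{equation}

\emph{Step 2: a smooth maximum over heights.} Fix $B$ and $v_B\in\partial B$. For $z\in\Z^n$ with $|z|\le C\sqrt y\,2^{\bar k}$, let
$$
\cA_z=\{\phi_{v_B}\in w_B(z+[0,1)^n),\ \osc_{\partial B}\phi\le K_1w_B\},\qquad F_z=F_{\cA_z}.
$$
Let $M$ be the number of these $z$. Choose $C_1$ so large that $Me^{-y}\le q^{100}$, and note that $\log M\lesssim1$. By Lemma \ref{reg} and \eqref{weights}, the union of the $\cA_z$ has $\e\la\cdot\ra$-probability at least $1-e^{-y}$. Put $u=qs_B\ge1$ and
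$$
\tilde F=u\log\sum_ze^{F_z/u}.
$$
Both $\tilde F$ and the free energy of the union are within $u\log M$ of $\max_zF_z$. So \eqref{restr} gives $|F-\tilde F|\lesssim u$ outside an event of probability $2e^{-y}$.

Given the potentials outside $B$, each $F_z$ is a free energy on $B$. Its boundary law has range $2K_1w_B$ around $w_Bz$. Let primes denote resampling of $B$. By $P(r_B)$ and a union bound,
$$\|\tilde F-\tilde F'\|_4\le\bigl\|\max_z|F_z-F_z'|\bigr\|_4\lesssim q^{-1}s_B.$$
By \eqref{infl}, also $\|F-F'\|_4\lesssim q^{-1}s_B$. H\"older's inequality on the exceptional events gives
\begin{equation}\label{soft}
\|D_B(F-\tilde F)\|_2\lesssim u+q^{25}q^{-1}s_B\lesssim qs_B.
\end{equation}

\emph{Step 3: linearization.} Fix a small cube $J\subset B$, and let $X_z=D_JF_z$. Let $\hat\omega_J$ be the weight $\omega_J$ computed with $B$ as the ambient cube. Apply Lemma \ref{reg} in $B$, conditionally on the potentials outside $B$. For all $p\ge1$ this gives
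$$
\|X_z\|_p\le Cp\,b_J,\qquad b_J:=K_1\hat\omega_Js_J\lesssim q^{-2}\hat\omega_Js_J.
$$
In particular, $\|\max_z|X_z|\|_4\lesssim b_J$ and $\p(|X_z|>Cyb_J)\le e^{-y}$.

Let $\pi_z$ be the probability weights proportional to $\exp(\e_JF_z/u)$. They do not depend on the potentials in $J$, and
$$
\tilde F=u\log\sum_ze^{\e_JF_z/u}+u\log\sum_z\pi_ze^{X_z/u}.
$$
The first term is annihilated by $D_J$. By Hoeffding's lemma, the second differs from $\sum_z\pi_zX_z$ by at most $\max_z|X_z|^2/(2u)$. Therefore
\begin{equation}\label{lin}
\Bigl\|D_J\tilde F-\sum_z\pi_zX_z\Bigr\|_2\lesssim\frac{b_J^2}u\lesssim q\,\hat\omega_J^2s_J,
\end{equation}
where the last step used \eqref{ratios}.

\emph{Step 4: the translates are nearly independent.} Let $F_z^{\rm loc}$ be defined like $F_z$, with the additional restriction that $|\phi_v-w_Bz|\le\rho_1$ for all $v\in B$. By \eqref{sup} applied in $B$, and by \eqref{restr}, we have $0\le F_z-F_z^{\rm loc}\le1$ outside an event of probability $2e^{-y}$.

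Let $Y_z$ be $F_z^{\rm loc}-\e_JF_z$ truncated to the interval $[-Cyb_J,Cyb_J]$. Then $\max_z|X_z-Y_z|\le1$ outside an event of probability $3Me^{-y}$. Hence
$$
\bigl\|\max_z|X_z-Y_z|\bigr\|_2\lesssim1+q^{25}b_J\lesssim q\,\hat\omega_Js_J,
$$
because $s_J\ge A\ge q^{-1}$.

Condition on the potentials outside $J$. The variable $Y_z$ depends on each $V_v$, $v\in J$, only through its restriction to the cube of radius $\rho_1$ around $w_Bz$. The translates of this cube by the $a_i$ are at mutual distance at least $\rho_1>\varrho$. By (A1), the variables $\tau_J^{a_i}D_JY_z$ are pairwise independent, and they are centered. So the conditional $L^2$ norm of $\bar\tau_JD_JY_z$ is at most
$$Cyb_JN^{-1/2}\lesssim q\,\hat\omega_Js_J.$$
The weights $\pi_z$ are constant under this conditioning, and $X_z=D_JX_z$. Combining the last two bounds with \eqref{lin} gives
$$\|\bar\tau_JD_J\tilde F\|_2\lesssim q\,\hat\omega_J^2s_J.$$

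By orthogonality, and by \eqref{avg} applied in $B$,
$$
\|\bar\tau_B\Pi_B\tilde F\|_2^2=\sum_{J\subset B}\|\e_{I\setminus J}\bar\tau_JD_J\tilde F\|_2^2\lesssim q^2\sum_{J\subset B}\hat\omega_J^4s_J^2\lesssim q^2s_B^2.
$$
This and \eqref{soft} prove \eqref{goal}.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{unif}]
Under the assumptions of Lemma \ref{isol}, \eqref{infl} and \eqref{avg} give $\cI_{\bar k}\lesssim s(R)^2$. Iterating \eqref{rec} $j$ times, starting at $k=1$, we obtain
$$
\Var F\le2^{-j}\cI_{\bar k}+\max_{1\le k\le\bar k-h}\cN_k\le Cj^C2^{-j}s(R)^2.
$$
Fix $j=j(d,n)$ so large that $Cj^C2^{-j}\le\varepsilon_0$, and set $c=\min(1/100,1/\bar k)$. Suppose that $A\ge2^j$ and $\sqrt A>\varrho$. Lemma \ref{tail} then shows that, for dyadic $R\ge2^{\bar k}$, the properties $P(r)$ with $r<R$ imply $P(R)$.

It remains to choose $A$ so that $P(R)$ holds for the finitely many $R<2^{\bar k}$. Let $F_0$ be the free energy with zero potential. Under its Gibbs measure, $\phi=h_Q+\beta^{-1/2}\psi$. Here $|h_Q|\le Kw(R)$, and $\psi$ is a centered Gaussian field whose law depends only on $R$. Choose $\varepsilon=\varepsilon(R)>0$ so that $\exp(\varepsilon\sum_v|\psi_v|^2)$ has mean at most $e$, and put
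$$
\xi_v=\sup_x\Bigl(|V_v(x)|-\varepsilon\bigl((|x|-Kw(R))^+\bigr)^2\Bigr).
$$
Then $|\sum_vV_v(\phi_v)|\le\sum_v\xi_v+\varepsilon\beta^{-1}\sum_v|\psi_v|^2$. It follows that $|F-F_0|\le1+\sum_v\xi_v$, where the lower bound on $F$ uses Jensen's inequality.

Covering $\R^n$ by unit cubes and using (A0) and (A2), we find $\e e^{\lambda_0\xi_v}\le C'(Kw(R))^n$. The constant $C'$ depends only on $R$, $n$ and the law of $V$. By independence and Jensen's inequality, for large $A$,
$$
\log\e\exp\frac{|F-\e F|}{s(R)}\le\frac{C''}A(1+\log A+\log K),
$$
where $C''$ does not depend on $A$, $K$, $\beta$ or $b$. Once $A$ is large enough, the right side is at most $\sqrt K$ for all $K\ge1$. This starts the induction.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main}]
First let $\beta<\infty$, and let $R$ be the dyadic number with $R/2<L\le R$. By Theorem \ref{unif}, Lemma \ref{reg} applies to $Q_L$ with $b=\delta_0$ and $K=1$. The bound \eqref{sup} reads $\max|\phi|^2\le CAL^{2\zeta}\,\Xi$. Since $\Xi$ is tame, $(ii)$ follows.

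For $(i)$, tile $Q_L$ by maximal dyadic cubes of side at most $R/2$. At most $C2^{k(d-1)}$ of them have side $2^{-k}R$, and these satisfy $\omega_J\le2^{k/4}$. The Efron--Stein inequality and \eqref{infl} give
$$
\Var F_L\le Cs(R)^2\sum_{k\ge1}2^{k(d-1)}\,2^{-k(d-2c)}\,k^22^{k/2}\le CA^2L^{d-2c}.
$$

Now consider $\beta=\infty$. The function $f\mapsto\max_\phi(H_{Q_L}(\phi)+f\cdot\phi)$ is convex on $(\R^n)^{Q_L^\circ}$, so the maximizer is unique for Lebesgue-a.e.\ $f$. Every linear form $f\cdot\phi$ equals $\ell_g(\phi)$ for some $g$. By a shear, the probability of uniqueness does not depend on $f$, and by Fubini's theorem it equals one. As $\beta\to\infty$, the free energy converges a.s.\ to the maximum, and the Gibbs measure converges weakly to the point mass at the maximizer. Fatou's lemma, applied to $(F_L-F_L')^2$ with $F_L'$ an independent copy and to the exponential in $(ii)$, completes the proof.
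\end{proof}

\end{document}
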